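\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
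\numberwithin{equation}{section}

\begin{document}

\title[Minimal varieties beyond the rank]{Minimal varieties in locally symmetric spaces beyond the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53C42 (primary) 22E40, 49Q20 (secondary)}

\begin{abstract}
For irreducible symmetric spaces of large rank $r$, we determine the exact range of codimensions in which every minimal submanifold of a finite volume quotient has volume comparable to that of the quotient. In codimension up to a fixed multiple of $r^2$, we show that minimal submanifolds of small volume are almost tangent to totally geodesic ones, and that a closed minimal submanifold either lies in a proper totally geodesic submanifold or carries a lattice in its fundamental group.
\end{abstract}

\maketitle

\section{Introduction}
\label{S:intro}

Let $X=G/K$ be an irreducible symmetric space of noncompact type, of dimension $N$ and rank $r$, where $G$ is the identity component of the isometry group. By a \emph{quotient} of $X$ we mean a manifold $M=\Gamma\backslash X$ with $\Gamma<G$ discrete and torsion free.\footnote{Every complete manifold covered by $X$ has a cover of this form, of degree bounded in terms of $X$.}

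If $V$ is a $k$-varifold in $M$, we write $|V|$ for its mass and call $N-k$ its codimension. It is \emph{stationary} if
\[ \int \Div_P Y\; dV(P)=0 \]
for all compactly supported $C^1$ vector fields $Y$, where $\Div_PY$ is the trace of $\nabla Y$ on the $k$-plane $P$. Closed immersed minimal submanifolds are examples of stationary integral varifolds; see \cite{Simon} for the general theory.

\begin{definition}
A plane $P\subset T_xX$ is \emph{degenerate} if it is contained in the tangent space of a totally geodesic submanifold of positive codimension. The \emph{index} $i(X)$ is the least codimension of such a submanifold. For a $k$-plane $P$, let $\vartheta(P)$ be the distance from $P$ to the degenerate $k$-planes in the Grassmannian of $T_xX$, truncated at $1$.
\end{definition}

The function $\vartheta$ is continuous and $G$-invariant, so it makes sense on every quotient. It is identically $1$ in codimension less than $i(X)$. The index was computed by Berndt and Olmos \cite{BO1,BO2}. We assume throughout that $r\ge 20$. Then $r\le i(X)\le 4r$, and $i(X)=r$ for the spaces of $\SL_{r+1}(\R)$ and $\SO(r,q)$, $q\ge r$. Put
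\begin{equation}
\label{E:d0}
h_0:=\Big\lfloor \frac{r-1}{19}\Big\rfloor,\qquad d_0:=\Big\lfloor \frac{3h_0(2h_0-1)}{2}\Big\rfloor .
\end{equation}
Thus $d_0\sim 3r^2/361$. For $\SL_{r+1}(\R)$ with $r$ large, this is about one sixtieth of $N$.

In which codimensions must a minimal submanifold of $M$ have volume comparable to $\vol(M)$? Our first theorem answers this question in large rank.

\begin{theorem}[Sharp range for the linear volume bound]
\label{T:sharp}
Suppose $r\ge 514$. There is $c=c(X)>0$ such that every nonzero stationary integral varifold $V$ of codimension less than $i(X)$, in any finite volume quotient $M$ of $X$, satisfies
\[ |V|\ge c\,\vol(M). \]
In codimension $i(X)$ there is no such constant, even for smooth closed submanifolds of closed quotients. For $\SL_{r+1}(\R)$ and $\SO(r,q)$ the same holds for $r\ge153$.
\end{theorem}

The bound comes from a result which remains valid far above the rank. It says that a minimal variety of relatively small volume has most of its tangent planes close to degenerate ones.

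\begin{theorem}[Small minimal varieties are almost degenerate]
\label{T:main}
For every $\epsilon>0$ there is $c=c(X,\epsilon)>0$ with the following property. Let $V$ be a stationary integral varifold of codimension at most $d_0$ in a finite volume quotient $M$ of $X$. If $0<|V|<c\,\vol(M)$, then $\int\vartheta\,dV<\epsilon|V|$.
\end{theorem}

In infinite volume the conclusion becomes exact.

\begin{theorem}[Infinite volume quotients and fundamental groups]
\label{T:infinite}
Let $M=\Gamma\backslash X$ be a quotient of $X$.
\begin{itemize}
\item[(a)] If $\Gamma$ is Zariski dense and $\vol(M)=\infty$, then $M$ carries a bounded smooth vector field $Y$ with $\Div_PY\le-1$ for all planes $P$ of codimension at most $d_0$.
\item[(b)] If, in addition, the injectivity radius of $M$ has a positive lower bound, then the homological dimension of $\Gamma$ is at most $N-d_0-1$.
\item[(c)] Let $\Gamma$ be arbitrary, and let $\Sigma$ be a complete connected immersed minimal submanifold of $M$ of finite volume and codimension at most $d_0$. Then either the image of $\pi_1(\Sigma)$ in $\Gamma$ is a lattice in $G$, or the universal cover of $\Sigma$ maps into a totally geodesic submanifold of $X$ of positive codimension.
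\end{itemize}
\end{theorem}

Linear lower bounds for the volume of minimal submanifolds in this setting were discovered by Fr\k{a}czyk and Lowe \cite{FL}, whose work is the closest to ours. For closed quotients they prove such a bound in codimension at most $\lfloor n/8\rfloor$ for $\SL_n(\R)$, in codimension at most a constant times the rank for the other split groups, and in codimension at most two for the octonionic hyperbolic plane. Theorem \ref{T:sharp} replaces $\lfloor n/8\rfloor$ by the optimal value $n-2$ for $n\ge154$. It also covers the non-split groups, where the threshold can be four times the rank. Fr\k{a}czyk and Lowe apply their bound to waist inequalities, which are also studied by Bader and Sauer \cite{BS}. Waist and systolic inequalities concern min-max or minimizing varieties, whereas the theorems above concern all stationary ones.

Connell, McReynolds and Wang \cite[Conjecture 1]{CMW} conjecture that a finitely generated Zariski dense $\Gamma$ which is not a lattice has homological dimension at most $N-r$. Assuming a lower bound on the injectivity radius and a condition on the growth of $\Gamma$, they obtain a gap between $r/8$ and $r/4$, depending on the type of $G$. When the limit cone is regular they obtain a gap proportional to $N$. Theorem \ref{T:infinite}(b) gives a gap quadratic in $r$ with no condition on growth or on the limit cone. For $r\ge153$ it proves their conjecture under their injectivity radius hypothesis. Part (c) is a counterpart of Frankel's theorem \cite{Frankel} on fundamental groups of minimal hypersurfaces in positive curvature.

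We do not determine the sharp range in small rank, and we have not optimized the constants in (\ref{E:d0}). Also, Theorem \ref{T:main} is a statement about tangent planes; it does not produce a closed totally geodesic submanifold near $V$.

The strategy resembles that of the maximum principle of Li and Zhou \cite{LZ}, which builds on White's \cite{White}: one contradicts stationarity with a single test vector field that decreases the area of every $k$-plane. In \cite{LZ} the field has to be tangent to the boundary, and it is built from an auxiliary structure, a pair of orthogonal foliations, for which tangency is automatic. Here the constraint is equivariance, and one of two auxiliary structures will always be available. The first is a line in a finite dimensional representation. It gives a convex function, as in Kempf--Ness \cite{KN}, whose gradient flow decreases the area of all nondegenerate planes. The second is rapid decay of matrix coefficients, which lets us sum exponentials of Busemann functions. This second construction is a variant of those in \cite{FL} and \cite{CMW}.

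The main new point is the dichotomy between the two structures (Proposition \ref{P:dichotomy}). It gives a rate of decay which exceeds the rate guaranteed by property (T) by a factor of order $r$. Its proof applies the biorthogonality argument of Fefferman and C\'ordoba \cite{Fefferman,Cordoba} to representations of small rank in the sense of Howe \cite{Howe}.

Section \ref{S:rank} establishes the dichotomy and Section \ref{S:fields} constructs the two test fields. Theorems \ref{T:sharp} and \ref{T:main} are proved in Section \ref{S:proof}, and Theorem \ref{T:infinite} in Section \ref{S:infinite}. The letters $c,C$ denote positive constants which may change from line to line.

\section{Representations of Small Rank}
\label{S:rank}

Let $\fg=\fk\oplus\fp$ be the Cartan decomposition at $o=eK$ and let $\fa\subset\fp$ be maximal abelian. Since $r\ge20$, the restricted root system is classical. Put $n=r+1$ in type $A$, and $n=r$ in types $B,C,D,BC$. After scaling the metric, $\fa$ is Euclidean $\R^n$ (its trace zero hyperplane in type $A$) with the roots in their standard form. Let $a(g)\in\fa^+$ be the Cartan projection of $g\in G$.

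Let $\Phi_1$ be the Weyl orbit of $e_1-e_2$. It consists of the roots $e_i-e_j$ in type $A$, and of the roots $\pm e_i\pm e_j$, $i\neq j$, otherwise. Let $\rho_1$ be the half sum of $\Phi_1^+$, and let $\rho$ be the half sum of all positive roots counted with multiplicity. Then
\begin{equation}
\label{E:rho}
\rho=m_1\rho_1+m_2(1,\dots,1),\qquad m_1\ge1,\quad m_2\ge0,
\end{equation}
with $m_2=0$ in types $A$ and $D$. On $\fa^+$ we have $\lan\rho_1,a\ran\ge c|a|$.

By the Serre relations there is a homomorphism $\SL_n(\R)\to G$ which takes $\SO(n)$ into $K$, and whose differential takes the elementary matrix $E_{ij}$ into the root space of $e_i-e_j$ and diagonal matrices to the corresponding elements of $\fa$. We use it to let $\SL_n(\R)$ act wherever $G$ does.

Call a unitary representation $\pi$ of $G$ \emph{$h$-tempered} if it is tempered, that is, weakly contained in the regular representation, as a representation of the upper left block $\SL_{2h}(\R)$. We use two standard facts.
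\begin{itemize}
\item[(F1)] If $\pi$ has no nonzero invariant vector, then neither has $\exp(\R E_{ij})$, by Moore's theorem. Moreover $\pi$ is then $1$-tempered, because a unitary representation of $\SL_2(\R)\ltimes\R^2$ without $\R^2$-invariant vectors is tempered on $\SL_2(\R)$. See \cite[Chapter V]{HT}.
\item[(F2)] In a tempered representation of a connected semisimple group with finite center, the matrix coefficient of two unit vectors fixed by the maximal compact subgroup is bounded by the Harish-Chandra function $\Xi$ \cite{CHH}. For every $\eta>0$ one has $\Xi(\exp a)\le C_\eta e^{-(1-\eta)\lan\rho',a\ran}$ on the positive chamber, where $\rho'$ is the half sum of the positive roots of that group.
\end{itemize}

The first lemma follows the method of Oh \cite{Oh}, with larger blocks in place of copies of $\SL_2$.

\begin{lemma}
\label{L:decay}
Let $\pi$ be $h$-tempered and let $v$ be a $K$-invariant unit vector. Let $I_1,\dots,I_b\subset\{1,\dots,n\}$ be disjoint sets of size $2h$. For $0<\eta<1$ and $a\in\fa$,
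\begin{equation}
\label{E:blocks}
|\lan\pi(\exp a)v,v\ran|\le C\exp\Big(-\frac{1-\eta}{2}\sum_{s=1}^b\ \sum_{i<j\in I_s}|a_i-a_j|\Big).
\end{equation}
If $h\le h_0$ and $0<\tau<\tau_h:=9h(2h-1)/|\Phi_1^+|$, then
\begin{equation}
\label{E:decay}
|\lan\pi(g)v,v\ran|\le Ce^{-\tau\lan\rho_1,a(g)\ran}\qquad(g\in G).
\end{equation}
The constants do not depend on $\pi$ or $v$.
\end{lemma}

\begin{proof}
The groups $\SL(I_s)$ are conjugate, so $\pi$ is tempered on each of them. It is then tempered on their product $L$, as one sees by disintegrating into irreducible representations of $L$, which are tensor products. Write $a=a'+a''$, where $a'$ lies in the Lie algebra of $L$ and $a''$ is constant on each $I_s$. Since $\exp a''$ centralizes $L$, both $v$ and $\pi(\exp a'')v$ are fixed by $\prod\SO(I_s)$. Now (F2) gives (\ref{E:blocks}).

For $h\le h_0$ we may take $b=9$, and the exponent then involves $9h(2h-1)$ roots from $\Phi_1$. The left side of (\ref{E:blocks}) is Weyl invariant, so we may average the exponent over the Weyl group. For $\alpha\in\Phi_1$ and $a\in\fa^+$, the average of $|\lan\alpha,wa\ran|$ is $2\lan\rho_1,a\ran/|\Phi_1^+|$. This gives (\ref{E:decay}).
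\end{proof}

For disjoint $I,J\subset\{1,\dots,n\}$, the $E_{ij}$ with $i\in I$ and $j\in J$ generate a vector group $U_{IJ}$. We identify $U_{IJ}$ and its dual with the space of $I\times J$ matrices, so that $\pi$ defines a projection valued measure on this space. For $|I|,|J|\ge m$, let $\cH_m(I,J)$ be the spectral subspace of the set $\{\rank<m\}$. The next lemma is a form of the rank filtration of Howe \cite{Howe} and Scaramuzzi \cite{Scaramuzzi}.

\begin{lemma}
\label{L:rank}
Suppose $2m+2\le n$. Then $\cH_m:=\cH_m(I,J)$ does not depend on $I,J$, and it is $G$-invariant. If $m=2h$ and $\cH_m=0$, then $\pi$ is $h$-tempered.
\end{lemma}

\begin{proof}
Let $I'\subset I$ and $J'\subset J$ have $m$ elements. Let $Z$ be the set of $I\times J$ matrices of rank at least $m$ whose $I'\times J'$ minor vanishes. If $\rank\xi\ge m$, this minor of $k\xi$ is a nonzero analytic function of $k\in\SO(I)\times\SO(J)$. Hence $\{k:k\xi\in Z\}$ is a null set for every $\xi$. By Fubini's theorem, the spectral projection of $Z$ annihilates $\pi(k)v$ for any given $v$ and almost every $k$. By continuity it annihilates $v$. Therefore $\cH_m(I,J)=\cH_m(I',J')$.

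It follows that $\cH_m(I',J')$ is unchanged when one index is replaced by an unused index. Such moves connect all pairs $(I',J')$, which proves the independence. A root $\beta$ involves at most two indices, and we can choose $I',J'$ avoiding them. Then $\beta+e_i-e_j$ is neither a root nor zero for $i\in I'$, $j\in J'$. So the root space of $\beta$ centralizes $U_{I'J'}$, and its exponentials preserve $\cH_m$. These exponentials, over all $\beta$, generate $G$.

If $\cH_m=0$, the spectral measure of $U_{I'J'}$ is carried by the invertible matrices. These admit an $\SL(I')$-equivariant Borel map to $\SL(I')$. By Mackey's imprimitivity theorem, $\pi$ is a multiple of the regular representation on $\SL(I')$.
\end{proof}

For the rest of this section, $\Omega$ is a standard Borel space with a Borel action of $G\times\R$. It carries a $\sigma$-finite measure $\mu$ which is preserved by $G$ and multiplied by $e^{\kappa t}$ under $t\in\R$, for some constant $\kappa$. The action of $\R$ may be trivial. We let $\pi$ be the representation of $G$ on $L^2(\Omega)$. An \emph{invariant set} is a Borel set invariant under $G\times\R$.

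Let $U=U_{IJ}$ have dimension $\ell$. For a function $\chi$ on its dual, let $T_\chi$ be the spectral multiplier. The \emph{spectrum} of $f\in L^2(\Omega)$ is the support of its spectral measure. The \emph{orbit functions} of $f$ are $f^\omega(x):=f(x^{-1}\omega)$, $x\in U$. By Minkowski's inequality, for almost every $\omega$,
\begin{equation}
\label{E:growth}
\int_U|f^\omega(x)|(1+|x|^2)^{-\ell}\,dx<\infty .
\end{equation}
For $\chi\in C_c^\infty$ we have $(T_\chi f)^\omega=\chi(-i\partial)f^\omega$. So the spectrum of $f$ lies in a given closed set if and only if the Fourier transform of almost every $f^\omega$ is supported there.

\begin{lemma}
\label{L:bilinear}
Suppose that $\pi$ is $h$-tempered and $n\ge19h+20$. Put $p=h\lfloor (n-h)/2h\rfloor$, and let $U=U_{IJ}$ with $|I|=p$, $|J|=p+h$. Let $1\le j\le 2h+1$, and let $S,S'$ be compact sets of matrices of rank $j$ such that every element of $S+S'$ has rank $2j$. If $v,v'\in L^2(\Omega)$ have spectra in $S,S'$ respectively, then $vv'=0$ almost everywhere.
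\end{lemma}

\begin{proof}
We have $p\ge(n-3h+1)/2>8h+10$. Hence $2j\le p$ and $hp>2(2h+1)^2\ge2j^2$. Fix $\eta>0$ such that $\sigma:=(1-\eta)h$ still satisfies $\sigma p>2j^2$.

Choose $0\le\chi\in C_c^\infty(\R^\ell)$ whose integer translates sum to $1$, and write $\chi(\xi)=\int\psi(y)e^{i\lan y,\xi\ran}dy$. For $0<\delta<1$ define
\[ A_\delta f:=\int_U|\psi(y)|\,\pi(y/\delta)f\,dy . \]

\textit{Step 1: If $E\subset\Omega$ is $K$-invariant and $\mu(E)<\infty$, then $\|A_\delta1_E\|_2^2\le C\delta^{\sigma p}$.}

Let $x\in U$ have singular values $s_1,\dots,s_p$. The corresponding unipotent element of $\SL_n(\R)$ has singular values $e^{\pm t_1},\dots,e^{\pm t_p}$ and $1$, where $e^{t_i}-e^{-t_i}=s_i$. Divide the $p$ pairs $\pm t_i$ into blocks of $h$ pairs. In each block, keep only the differences between an entry $t_i$ and an entry $-t_{i'}$. Then (\ref{E:blocks}) gives
\[ \lan\pi(x)1_E,1_E\ran\le Ce^{-\sigma\sum t_i}\le C\det(xx^T)^{-\sigma/2}. \]
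It follows that
\[ \|A_\delta1_E\|_2^2\le C\delta^{\sigma p}\int_U\Psi(y)\det(yy^T)^{-\sigma/2}dy, \]
where $\Psi$, the autocorrelation of $|\psi|$, is bounded and rapidly decreasing. Now $\det(yy^T)^{1/2}$ is the product of the distances from each row of $y$ to the span of the preceding rows. These spans have codimension greater than $h>\sigma$. Integrating one row at a time shows that the integral is finite.

\textit{Step 2: An overlap bound.} For $z\in\mathbb Z^\ell$ put $\chi_z(\xi)=\chi(\xi/\delta-z)$. Let $Z$ be the set of $z$ for which $\spt\chi_z$ meets $S$, and define $Z'$ likewise from $S'$. We claim that each point lies in at most $C\delta^{-2j^2}$ of the sets $\spt\chi_z+\spt\chi_{z'}$ with $(z,z')\in Z\times Z'$.

The matrices of rank $j$ form an embedded submanifold $R_j$ of dimension $j(2p+h-j)$. Addition maps an open neighborhood of $S\times S'$ in $R_j\times R_j$, namely the pairs whose sum has rank $2j$, to $R_{2j}$. This map is equivariant under $\GL_p\times\GL_{p+h}$, which is transitive on $R_{2j}$. So it is a submersion, and its fibers have dimension $2\dim R_j-\dim R_{2j}=2j^2$. By compactness, the pairs in $S\times S'$ whose sum is within $C\delta$ of a given point can be covered by $C\delta^{-2j^2}$ balls of radius $\delta$. The claim follows.

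\textit{Step 3: Conclusion.} Let $f,f'$ be bounded functions supported in a set $E$ as in Step 1. Put
\[ f_z:=T_{\chi_z}f=\int_U\psi(y)e^{-i\lan y,z\ran}\pi(y/\delta)f\,dy . \]
The numbers $f_z(\omega)$ are, up to a constant, the Fourier coefficients of the periodization of $\psi(y)f^\omega(y/\delta)$. Parseval's identity and the Cauchy--Schwarz inequality give the pointwise bound
\[ \sum_z|f_z|^2\le CA_\delta|f|^2\le CA_\delta1_E, \]
and the same holds for $f'$. The product $f_zf'_{z'}$ is in $L^2$. Its orbit functions show that its spectrum lies in $\spt\chi_z+\spt\chi_{z'}$. With $T=\sum_ZT_{\chi_z}$ and $T'=\sum_{Z'}T_{\chi_{z'}}$, Steps 1 and 2 give
\[ \|Tf\cdot T'f'\|_2^2\le C\delta^{-2j^2}\sum_{z,z'}\|f_zf'_{z'}\|_2^2\le C\delta^{-2j^2}\|A_\delta1_E\|_2^2\le C\delta^{\sigma p-2j^2}. \]
The right side tends to $0$ with $\delta$. The operators $T,T'$ are contractions, $Tv=v$ and $T'v'=v'$. Letting $\delta\to0$, we obtain for every set $E'$ of finite measure
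\[ \int_{E'}|vv'|\,d\mu\le\|v-f\|_2\|v'\|_2+\|f\|_2\|v'-f'\|_2 . \]
The superlevel sets of a positive $K$-invariant integrable function exhaust $\Omega$, so the admissible $f,f'$ are dense in $L^2$. Hence $vv'=0$.
\end{proof}

\begin{definition}
An \emph{equivariant line} on an invariant set $\Omega'$ is a Borel map $z:\Omega'\to\mathbb P(\mathcal E)$, where $\mathcal E$ is a finite dimensional real algebraic representation of $G$, such that $z$ is $G$-equivariant and $\R$-invariant, and no value of $z$ is fixed by $G$.
\end{definition}

\begin{proposition}
\label{P:dichotomy}
Suppose that $L^2(\Omega)$ has no nonzero $G$-invariant vector. Then either $\pi$ is $h_0$-tempered, or some invariant set of positive measure carries an equivariant line.
\end{proposition}

\begin{proof}
Suppose $\pi$ is not $h_0$-tempered. By (F1) there is $1\le h<h_0$ such that $\pi$ is $h$-tempered but not $(h+1)$-tempered. Then $n\ge19h_0+1\ge19h+20$. Take $U$ and $p$ as in Lemma \ref{L:bilinear}. We have $\cH_{2h+2}\ne0$ by Lemma \ref{L:rank}, and $\cH_1=0$ by (F1). Choose $1\le j\le2h+1$ with $\cH_j=0\ne\cH_{j+1}$. The spectral measure of every vector in $\cH_{j+1}$ is carried by the matrices of rank exactly $j$.

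Fix a Borel function $v$ representing a nonzero element of $\cH_{j+1}$. After discarding an invariant null set, $g\mapsto v(g^{-1}\omega)$ is locally integrable on $G\times\R$ for all $\omega$. For $f\in C_c^\infty(G\times\R)$ put
\[ v_f(\omega):=\int_{G\times\R} f(g)v(g^{-1}\omega)\,dg . \]
The space $\cH_{j+1}$ is invariant under $G$, and also under $\R$, which commutes with $G$. So $v_f\in\cH_{j+1}$.

Let $\mathcal U$ be the space of elements of degree at most $2j(2\ell+1)$ in the complex enveloping algebra of $\fg$. It acts on the functions $f$ through the left regular representation. Define
\[ \mathcal I(\omega):=\{D\in\mathcal U: v_{Df}(\omega)=0\text{ for all }f\}. \]
It is enough to let $f$ range over a countable dense set $\mathcal F$, so $\mathcal I$ is a Borel map. It is $\R$-invariant, and $\mathcal I(g\omega)=\operatorname{Ad}(g)\mathcal I(\omega)$ for $g\in G$. Regard $\mathcal U$ as a real vector space. On the invariant set where $\mathcal I(\omega)$ is not $\operatorname{Ad}(G)$-invariant, the top exterior power of $\mathcal I(\omega)$ is an equivariant line in the exterior algebra of $\mathcal U$. We show that this set has positive measure.

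Let $\operatorname{Sp}(\omega)$ be the closure of the union of the supports of the Fourier transforms of $v_f^\omega$, $f\in\mathcal F$. For almost every $\omega$ it is contained in $\{\rank\le j\}$.

\textit{Claim 1: For $\omega$ in a set of positive measure, $\operatorname{Sp}(\omega)$ contains a matrix $\xi_0$ of rank $j$.}

\textit{Proof of Claim 1:} Otherwise every $v_f$, $f\in\mathcal F$, has spectrum in $\{\rank<j\}$. Since $\cH_j=0$, they all vanish, and so $v=0$.

\textit{Claim 2: For almost every $\omega$, we have $\rank(\xi+\xi')<2j$ for all $\xi,\xi'\in\operatorname{Sp}(\omega)$.}

\textit{Proof of Claim 2:} For each rational ball choose a smooth bump function which is positive exactly on that ball. Consider two of them, $\chi$ and $\chi'$, with $\spt\chi+\spt\chi'\subset\{\rank\ge2j\}$. Let $S,S'$ be the intersections of their supports with $\{\rank\le j\}$. If both are nonempty, they satisfy the hypotheses of Lemma \ref{L:bilinear}. So in all cases $T_\chi v_f\cdot T_{\chi'}v_{f'}=0$ almost everywhere. Thus, for almost every $\omega$ and all of the countably many choices of $\chi,\chi',f,f'$,
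\[ \chi(-i\partial)v_f^\omega\cdot\chi'(-i\partial)v_{f'}^\omega=0\quad\text{on }U. \]
Both factors have compactly supported Fourier transform, so they are real analytic, and one of them vanishes identically. If $\xi,\xi'\in\operatorname{Sp}(\omega)$ had a sum of rank at least $2j$, we could choose small balls around them, and then $f,f'$, so that neither factor vanishes. This proves Claim 2.

Take $\omega$ satisfying both claims and (\ref{E:growth}) for all $v_f$, $f\in\mathcal F$. Let $Q(\xi)$ be any $2j\times2j$ minor of $\xi_0+\xi$. It vanishes on $\operatorname{Sp}(\omega)$. By (\ref{E:growth}), the Fourier transform of $v_f^\omega$ has order at most $2\ell$. A distribution of order at most $2\ell$ is annihilated by any smooth function whose derivatives up to that order vanish on its support \cite[Theorem 2.3.3]{Hormander}. Hence $Q(-i\partial)^{2\ell+1}v_f^\omega=0$. Evaluating at $0$ shows that $Q(-i\partial)^{2\ell+1}$, viewed in $\mathcal U$, belongs to $\mathcal I(\omega)$.

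Suppose that $\mathcal I(\omega)$ is $\operatorname{Ad}(G)$-invariant. Then $\mathcal I$ is constant along the orbit of $\omega$ and contains $(Q\circ k)(-i\partial)^{2\ell+1}$ for all $k\in\SO(p)\times\SO(p+h)$. These operators therefore annihilate every $v_f^\omega$, so $Q\circ k$ vanishes on $\operatorname{Sp}(\omega)$. In particular $\rank(\xi_0+k\xi_0)<2j$ for all $k$. This is false: since $2j\le p$, some $k$ makes the row and column spaces of $k\xi_0$ orthogonal to those of $\xi_0$. So $\mathcal I(\omega)$ is not invariant, and the proposition follows.
\end{proof}

\section{Test Vector Fields}
\label{S:fields}

Each alternative of Proposition \ref{P:dichotomy} leads to a test field. We begin with the one attached to a line.

\begin{lemma}
\label{L:convex}
Let $\mathcal E$ be a finite dimensional real representation of $G$. There are smooth vector fields $Y_z$ on $X$, depending continuously and equivariantly on $z\in\mathbb P(\mathcal E)$, with $|Y_z|+|\nabla Y_z|\le C(\mathcal E)$ and $\Div_PY_z\le0$ for all planes $P$. If $z$ is not fixed by $G$, then:
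\begin{itemize}
\item[(i)] $\Div_PY_z=0$ only if $P$ is degenerate;
\item[(ii)] a connected immersed submanifold on whose tangent planes $\Div_PY_z$ vanishes lies in a totally geodesic submanifold of positive codimension.
\end{itemize}
\end{lemma}

\begin{proof}
Give $\mathcal E$ an inner product for which $K$ acts orthogonally and $\fp$ symmetrically. Let $u$ be a unit vector spanning $z$, and put $b(go)=\log|g^{-1}u|$ and $Y_z=-\nabla b$. Rescaling $u$ changes $b$ by a constant, so $Y_z$ is equivariant. For $\xi\in\fp=T_oX$,
\[ db(\xi)=-\lan\xi u,u\ran,\qquad \nabla^2b(\xi,\xi)=2\big(|\xi u|^2-\lan\xi u,u\ran^2\big). \]
This gives the bounds and the sign at $o$, and hence everywhere by equivariance.

The null space of $\nabla^2b$ at $o$ is $\fm=\{\xi\in\fp:\xi u\in\R u\}$. It is the intersection of $\fp$ with a subalgebra, so it is a Lie triple system, and $\exp(\fm)o$ is totally geodesic. If $z$ is not fixed, then $\fm\ne\fp$, because $\fp$ generates $\fg$. This proves (i).

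For (ii), we may assume that the submanifold passes through $o$. Write a smooth curve in it starting at $o$ as $g(t)o$, with $g(0)=e$ and $\xi(t):=g^{-1}g'\in\fp$. The hypothesis says that $\xi(t)$ preserves the line $g(t)^{-1}z$. Since $(g^{-1}u)'=-\xi g^{-1}u$, this line is constant, and so $\xi(t)\in\fm$. Thus $g(t)$ stays in the connected subgroup with Lie algebra $[\fm,\fm]+\fm$, whose orbit through $o$ is $\exp(\fm)o$.
\end{proof}

\begin{lemma}
\label{L:kernel}
There are $0<\tau'<\tau_{h_0}$ and a smooth positive $K$-invariant function $F$ on $X$ with the following properties.
\begin{itemize}
\item[(i)] $\int_GF(go)\,e^{-\tau'\lan\rho_1,a(g)\ran}dg<\infty$.
\item[(ii)] Let $f\ge0$ be a Borel function on $G$, and suppose that $\varphi(x):=\int_GF(g^{-1}x)f(g)\,dg$ is finite and positive at one point. Then $Y=\nabla\log\varphi$ is smooth on $X$ and satisfies $|Y|+|\nabla Y|\le C$ and $\Div_PY\le-c$ for all planes $P$ of codimension at most $d_0$. Here $c$ and $C$ depend only on $X$.
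\end{itemize}
\end{lemma}

\begin{proof}
For $0<\tau<\tau_{h_0}\le1$ put $\lambda=2\rho-\tau\rho_1$. By (\ref{E:rho}), $\lambda\in\fa^+$. Let $\Lambda$ be the maximum of $\lan\alpha,\lambda\ran$ over all roots $\alpha$. In type $A$, $\lambda$ is a multiple of $\rho_1$, and
\[ \frac{\lan\rho_1,\lambda\ran}{\Lambda}=\frac{|\rho_1|^2}{n-1}=\frac{n(n+1)}{12}>\frac{|\Phi_1^+|}{6}. \]
In the other types $\rho_1=(n-1,\dots,1,0)$, $\lambda_i\ge\lambda_1(n-i)/(n-1)$ and $\Lambda\le2\lambda_1$. So
\[ \frac{\lan\rho_1,\lambda\ran}{\Lambda}\ge\frac{\sum_i(n-i)^2}{2(n-1)}=\frac{n(2n-1)}{12}>\frac{|\Phi_1^+|}{6}. \]
Since $\tau_{h_0}|\Phi_1^+|/6\ge d_0$, we can fix $\tau<\tau'<\tau_{h_0}$ with
\[ c_0:=\tau\lan\rho_1,\lambda\ran-d_0\Lambda>0 . \]

Let $b$ be the multiple of a Busemann function which satisfies $b(\exp(a)o)=\lan\lambda,a\ran$ for $a\in\fa$ and is associated with the ray $\exp(-t\lambda)o$. At every point $|\nabla b|=|\lambda|$. The eigenvalues of $\nabla^2b$ are $0$ and the numbers $\lan\alpha,\lambda\ran$ for positive roots $\alpha$, with multiplicity. Hence, for $P$ of codimension at most $d_0$,
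\begin{equation}
\label{E:trace}
e^{b}\,\tr_P\nabla^2e^{-b}\le|\lambda|^2-2\lan\rho,\lambda\ran+d_0\Lambda=-c_0 .
\end{equation}

Put $F_0(x)=\min_{k\in K}e^{-b(kx)}$. This function is $K$-invariant, $\log F_0$ is Lipschitz, and $F_0(go)\le e^{-\lan\lambda,a(g)\ran}$. At each point $x$ it is touched from above by a rotate of $e^{-b}$. So if $\{v_i\}$ is an orthonormal basis of $P\subset T_xX$, then (\ref{E:trace}) gives, as $t\to0$,
\begin{equation}
\label{E:difference}
\sum_i\big(F_0(\exp_xtv_i)+F_0(\exp_x(-tv_i))-2F_0(x)\big)\le-(c_0-o(1))t^2F_0(x).
\end{equation}
The error is uniform in $x$ and $P$, since a transitive group of isometries changes $b$ only by constants.

Let $F(x)=\int_G\beta(g)F_0(g^{-1}x)\,dg$, where $\beta\in C_c^\infty(G)$ is nonnegative, nonzero and bi-$K$-invariant. Convolution of bi-$K$-invariant functions is commutative, so we also have $F=F_0*\beta$. The second expression shows that $F$ is smooth and comparable to $F_0$, with $|\nabla^mF|\le C_mF$ for all $m$. The first shows that $F$ satisfies (\ref{E:difference}), and therefore $\tr_P\nabla^2F\le-c_0F$.

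The Haar density in Cartan coordinates is at most $Ce^{2\lan\rho,a\ran}$. So the integral in (i) is at most $C\int_{\fa^+}e^{-(\tau'-\tau)\lan\rho_1,a\ran}da<\infty$. In (ii), the bounds $|\nabla^mF|\le C_mF$ show that $\varphi$ is finite, positive and smooth everywhere, and satisfies the same differential inequalities as $F$. Finally, $\Div_PY\le\varphi^{-1}\tr_P\nabla^2\varphi\le-c_0$.
\end{proof}

\section{Proof of Theorems \ref{T:sharp} and \ref{T:main}}
\label{S:proof}

Suppose that Theorem \ref{T:main} fails. Then there are $\epsilon>0$, $k\ge N-d_0$, and nonzero stationary integral $k$-varifolds $V_i$ in finite volume quotients $M_i=\Gamma_i\backslash X$ such that
\begin{equation}
\label{E:contra}
\frac{|V_i|}{\vol(M_i)}\to0,\qquad\int\vartheta\,dV_i\ge\epsilon|V_i| .
\end{equation}
We view $V_i$ from a random point and pass to a limit. As there is no upper bound on densities, we work with varifolds up to constant factors.

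Fix $L$ so large that $w(x):=e^{-L\dist(o,x)}$ satisfies $\int_Xe^{\dist(o,x)}w<\infty$. For a $k$-varifold $W$ in $X$ put $\|W\|:=\int w\,dW$. Let $\Omega$ be the set of stationary $W$ with $0<\|W\|<\infty$. The group $G$ acts on $\Omega$ by translation, and $t\in\R$ acts by multiplication by $e^t$. Give $B:=\{W\in\Omega:\|W\|=1\}$ the topology of weak convergence of the probability measures $wW$. It is a Polish space. For each $g$, the function $\|gW\|$ is continuous on $B$ and bounded away from $0$ and $\infty$, and $W\mapsto gW/\|gW\|$ is continuous.

Let $\tilde V_i$ be the lift of $V_i$ to $X$, and normalize Haar measure so that it projects to the volume of $X$. For $f\ge0$ on $X$, unfolding gives
\begin{equation}
\label{E:unfold}
\int_{\Gamma_i\backslash G}\Big(\int f\,d(g^{-1}\tilde V_i)\Big)dg=|V_i|\int_Xf .
\end{equation}
The same holds with $\vartheta f$ in place of $f$ on the left and $\int\vartheta\,dV_i$ in place of $|V_i|$ on the right.

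Put $u_i(\Gamma_ig)=\|g^{-1}\tilde V_i\|$. Let $\nu_i$ be the image on $B$ of the probability measure $u_i\,dg/\int u_i$ under $g\mapsto g^{-1}\tilde V_i/u_i(g)$. By (\ref{E:unfold}), the $\nu_i$-mean of $\int e^{\dist(o,x)}w\,dW$ is finite and independent of $i$. The sublevel sets of this function on $B$ are compact. So a subsequence of $\nu_i$ converges to a probability measure $\nu$ on $B$.

If $\Theta:\Omega\to[0,\infty]$ is Borel and homogeneous of degree one, then
\begin{equation}
\label{E:transport}
\int_B\Theta(gW)\,d\nu=\int_B\Theta(W)\,d\nu\qquad(g\in G).
\end{equation}
Indeed, this holds for $\nu_i$ by invariance of the measure on $\Gamma_i\backslash G$. It passes to the limit when $\Theta$ is bounded and continuous on $B$, and the general case follows.

Following Maharam \cite{Maharam}, let $\mu$ be the image on $\Omega$ of $s^{-2}ds\times\nu$ under $(s,W)\mapsto sW$, $s>0$. It is $G$-invariant by (\ref{E:transport}), since $\int_0^\infty f(sW)s^{-2}ds$ is homogeneous of degree one in $W$. So $(\Omega,\mu)$ is a space of the kind considered in Section \ref{S:rank}. By (\ref{E:contra}), we have $\int_B\int\vartheta w\,dW\,d\nu\ge\epsilon$. Hence the invariant set
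\[ \Omega_*:=\Big\{W\in\Omega:\int\vartheta\,dW>0\Big\} \]
has positive measure.

\begin{lemma}
\label{L:noinv}
$L^2(\Omega)$ has no nonzero $G$-invariant vector.
\end{lemma}

\begin{proof}
By the monotonicity formula, every unit ball of $X$ centered on $\spt\tilde V_i$ carries mass at least $c$. Let $Z_i\subset\Gamma_i\backslash G$ be the preimage of the $R$-neighborhood of $\spt V_i$. Applying (\ref{E:unfold}) to the indicator function of the ball of radius $R+1$ shows that $Z_i$ has measure at most $C_R|V_i|$. Applying it to the part of $w$ outside the ball of radius $R$ shows that the integral of $u_i$ off $Z_i$ is at most $\epsilon_R\int u_i$, where $\epsilon_R\to0$ as $R\to\infty$.

Consider the $K$-invariant unit vector $v_i=(u_i/\int u_i)^{1/2}$ in $L^2(\Gamma_i\backslash G)$. By the Cauchy--Schwarz inequality, its projection to the constants has norm at most
\[ \big(C_R|V_i|/\vol(M_i)\big)^{1/2}+\epsilon_R^{1/2}. \]
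By (\ref{E:contra}), this projection tends to $0$. The orthogonal complement of the constants is $1$-tempered by (F1). The matrix coefficient of $v_i$ at $g$ equals $\int_B\|gW\|^{1/2}d\nu_i$. So (\ref{E:decay}) gives in the limit
\[ \zeta(g):=\int_B\|gW\|^{1/2}d\nu\le Ce^{-c\lan\rho_1,a(g)\ran}. \]

The sets $E_t=\{\|W\|>t\}$, $t>0$, exhaust $\Omega$, and
\[ \mu(E_t\cap g^{-1}E_t)=t^{-1}\int_B\min(1,\|gW\|)\,d\nu\le t^{-1}\zeta(g)\to0\qquad(g\to\infty). \]
A nonzero invariant vector would give a set $A$ with $0<\mu(A)<\infty$ which is $G$-invariant up to null sets. For small $t$ we would have $\mu(A\cap E_t)>\frac23\mu(A)$, and so $\mu(E_t\cap g^{-1}E_t)\ge\frac13\mu(A)$ for all $g$. This is a contradiction.
\end{proof}

The next lemma lets us use equivariant test fields in place of compactly supported ones. It is an instance of the mass transport principle (compare \cite{AL}).

\begin{lemma}
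\label{L:max}
Let $\Omega'\subset\Omega$ be an invariant set. Let $W\mapsto Y_W$ be a Borel, $G$-equivariant and $\R$-invariant map from $\Omega'$ to $C^1$ vector fields on $X$. Suppose that $|Y_W|+|\nabla Y_W|\le C$ and $\Div_PY_W\le0$ for all $k$-planes $P$. Then for almost every $W\in\Omega'$, we have $\Div_PY_W=0$ for $W$-almost every $P$.
\end{lemma}

\begin{proof}
For a compactly supported continuous vector field $Z$ put
\[ J(Z):=\int_{B\cap\Omega'}\int\lan Z^P,Y_W\ran\,dW(P)\,d\nu(W), \]
where $Z^P$ is the projection of $Z$ to $P$. The inner integral is homogeneous of degree one in $W$ and bounded on $B$. By (\ref{E:transport}), $J$ is a $G$-invariant vector valued measure on the homogeneous space $X$. It is therefore given by an invariant vector field. As $K$ fixes no nonzero vector of $\fp$, we get $J=0$.

For $0\le\beta\in C_c^\infty(X)$, test the stationarity of each $W$ with $\beta Y_W$. This gives
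\[ \int_{B\cap\Omega'}\int\beta\,\Div_PY_W\,dW\,d\nu=-J(\nabla\beta)=0 . \]
The integrand is nonpositive. Using countably many $\beta$ proves the lemma.
\end{proof}

Suppose that an invariant subset of $\Omega_*$ of positive measure carries an equivariant line $z$. Apply Lemma \ref{L:max} to the fields $Y_{z(W)}$ of Lemma \ref{L:convex}. For almost every $W$ in this subset, $W$-almost every plane is then degenerate. This contradicts the definition of $\Omega_*$. By Lemma \ref{L:noinv} and Proposition \ref{P:dichotomy}, $L^2(\Omega_*)$ is therefore $h_0$-tempered.

The functions $v_R(W)=R^{-1/2}\|W\|^{1/2}1_{\{1\le\|W\|\le e^R\}}$ on $\Omega_*$ are $K$-invariant and have $L^2$ norm at most $1$. Their matrix coefficients are
\[ \int_{B\cap\Omega_*}\|gW\|^{1/2}\Big(1-\frac{\big|\log\|gW\|\big|}{R}\Big)_+d\nu . \]
Take $\tau'$ and $F$ from Lemma \ref{L:kernel}. Applying (\ref{E:decay}) and letting $R\to\infty$, we find
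\begin{equation}
\label{E:fast}
\int_{B\cap\Omega_*}\|gW\|^{1/2}d\nu\le Ce^{-\tau'\lan\rho_1,a(g)\ran}.
\end{equation}
Now define
\[ \varphi_W(x):=\int_GF(g^{-1}x)\,\|g^{-1}W\|^{1/2}dg . \]
By (\ref{E:fast}), Lemma \ref{L:kernel}(i) and the unimodularity of $G$, the function $\varphi_W(o)$ is $\nu$-integrable on $B\cap\Omega_*$. So $\varphi_W$ is finite on an invariant set of full measure in $\Omega_*$. We have $\varphi_{gW}(gx)=\varphi_W(x)$ and $\varphi_{sW}=s^{1/2}\varphi_W$. Thus $Y_W=\nabla\log\varphi_W$ is $G$-equivariant and $\R$-invariant. By Lemma \ref{L:kernel}(ii), it is bounded in $C^1$ and satisfies $\Div_PY_W\le-c$ for every $k$-plane. This contradicts Lemma \ref{L:max}, and Theorem \ref{T:main} is proved. \qed

\begin{proof}[Proof of Theorem \ref{T:sharp}]
We have $r\le19h_0+19$. If $r\ge514$, then $h_0\ge27$, and (\ref{E:d0}) gives $d_0\ge4r-1\ge i(X)-1$. If $r\ge153$, then $h_0\ge8$ and $d_0\ge r-1$. In codimension less than $i(X)$ we have $\vartheta\equiv1$. So the volume bound is Theorem \ref{T:main} with $\epsilon=1$.

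For sharpness we use Borel's construction of cocompact lattices \cite{Borel}. By \cite{BO2}, the index is attained by the orbit through $o$ of a block diagonal subgroup $H$ in the usual matrix model of $G$, such as $\GL_r(\R)<\SL_{r+1}(\R)$. In this model $\fk$, $\fp$ and the Lie algebra of $H$ are defined over $\mathbb Q$. The span of $\fk_{\mathbb Q}$ and $2^{1/4}\fp_{\mathbb Q}$ over $\mathbb Q(\sqrt2)$ is a form of $\fg$ whose Galois conjugate is compact, and $H$ is defined over $\mathbb Q(\sqrt2)$ in this form. So a torsion free arithmetic subgroup $\Gamma$ is cocompact in $G$, and $\Gamma\cap H$ is cocompact in $H$. This gives a closed immersed totally geodesic submanifold $\Sigma$ of codimension $i(X)$ in $\Gamma\backslash X$.

Since $H$ is algebraic, $\Gamma\cap H$ is the intersection of the finite index subgroups $(\Gamma\cap H)\Gamma(m)$, where $\Gamma(m)$ runs over the principal congruence subgroups. It has infinite index in $\Gamma$. Hence $\Sigma$ lifts, with the same volume, to covers of arbitrarily large degree.
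\end{proof}

\section{Proof of Theorem \ref{T:infinite}}
\label{S:infinite}

(a) Take $\Omega=\Gamma\backslash G$, with $\R$ acting trivially. As the volume is infinite, $L^2(\Omega)$ has no nonzero invariant vector. The only nonempty invariant set is $\Omega$. An equivariant line on $\Omega$ would have a value fixed by $\Gamma$, and hence by $G$, since $\Gamma$ is Zariski dense. So there is none, and $L^2(\Omega)$ is $h_0$-tempered by Proposition \ref{P:dichotomy}.

Let $v\in C_c(\Gamma\backslash G)$ be nonnegative, nonzero and $K$-invariant. The function $\varphi(x)=\int_GF(g^{-1}x)v(\Gamma g)\,dg$ is positive and $\Gamma$-invariant, and
\[ \int_{\Gamma\backslash G}\varphi(go)v(\Gamma g)\,dg=\int_GF(go)\lan\pi(g)v,v\ran\,dg . \]
The right side is finite by (\ref{E:decay}) and Lemma \ref{L:kernel}(i). So $\varphi$ is finite somewhere. By Lemma \ref{L:kernel}(ii), a multiple of $\nabla\log\varphi$ descends to the required field $Y$.

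\medskip
(b) We follow the argument of Kapovich \cite{Kapovich} and of \cite{CMW}. Since $M$ has bounded geometry, it has a triangulation by uniformly bi-Lipschitz simplices. The Federer--Fleming projection then gives $\epsilon_0>0$ such that any Lipschitz map from a finite $k$-complex to $M$ of $k$-volume less than $\epsilon_0$ is homotopic into the $(k-1)$-skeleton.

Let $k\ge N-d_0$. A class in $H_k(M)$, with any local coefficients, is carried by a Lipschitz map from a finite $k$-complex. The flow of $Y$ is complete, and at time $t$ it multiplies $k$-volume by at most $e^{-t}$. So the map is homotopic into the $(k-1)$-skeleton, and the class vanishes. As $M$ is aspherical, this proves (b).

\medskip
(c) Let $\Gamma'$ be the image of $\pi_1(\Sigma)$, and lift $\Sigma$ to $M'=\Gamma'\backslash X$. Let $Y$ be a bounded smooth field on $M'$ with $\Div_{T\Sigma}Y\le0$. Since $\Sigma$ is complete, it has compactly supported Lipschitz functions $0\le\beta_R\uparrow1$ with $|\nabla\beta_R|\le1/R$. By minimality,
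\[ \Big|\int_\Sigma\beta_R\Div_{T\Sigma}Y\Big|=\Big|\int_\Sigma\lan\nabla\beta_R,Y\ran\Big|\le\frac{\vol(\Sigma)\sup|Y|}{R}. \]
Hence $\Div_{T\Sigma}Y\equiv0$.

If $\Gamma'$ is Zariski dense, this and (a) force $\vol(M')<\infty$, so $\Gamma'$ is a lattice. Otherwise Chevalley's theorem gives a line $z$, in a finite dimensional representation, which is fixed by $\Gamma'$ but not by $G$. The field $Y_z$ of Lemma \ref{L:convex} descends to $M'$, so its divergence vanishes on the tangent planes of $\Sigma$. Lemma \ref{L:convex}(ii), applied to the universal cover of $\Sigma$, completes the proof. \qed

\end{document}
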